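\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\LL{{\mathbb L}}
\def\co{{\mathcal O}}
\def\cu{{\mathcal U}}
\def\hM{\widehat{\mathcal M}}
\def\ge{\geqslant}
\def\le{\leqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Determinantal ideals and the strong monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a product of spaces of generic, symmetric and skew-symmetric
complex matrices, and let $I$ be an ideal stable under row and column
operations. We show that every pole of the motivic zeta function of $I$ is a
root of its Bernstein--Sato polynomial. This proves the strong monodromy
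conjecture for minors and Pfaffians of every size, and for the Brill--Noether
loci of a general curve. We also show that each Rees valuation of an arbitrary
ideal on a smooth variety gives a root. Our theorem extends results of Howald,
Musta\c{t}\u{a}, and Yuen on monomial ideals and of L\H{o}rincz, Raicu,
Walther, and Weyman on maximal minors.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex variety, $I\subset\co_X$ a nonzero ideal, and $x$ a
point of $X$. Budur, Musta\c{t}\u{a}, and Saito \cite{BMS} attach to these data
a \emph{Bernstein--Sato polynomial} $b_{I,x}(s)$. Measuring the arcs at $x$ by
their order of contact with $I$ gives a second invariant, the \emph{motivic
zeta function} $Z_{I,x}(T)$ of Denef and Loeser \cite{DL,DL2}. Its coefficients
lie in the completed Grothendieck ring of varieties $\hM$, in which we write
$\LL$ for the class of the affine line.

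A divisor on a log resolution of $I$, with log discrepancy $A$ and along which
$I$ has order $N>0$, contributes a denominator $1-\LL^{-A}T^N$ to $Z_{I,x}$.
Putting $T=\LL^{-s}$, one calls $-A/N$ a candidate pole. Many candidates
cancel, and the \emph{strong monodromy conjecture} of Igusa, Denef, and Loeser
predicts that those which survive are roots of $b_{I,x}$. Precisely,
\begin{equation}\label{E:SMC}
Z_{I,x}(T)\in \hM\Bigl[\,T,\ \frac{1}{1-\LL^{-A}T^N}\ :\
A,N\ge 1,\ b_{I,x}(-A/N)=0\Bigr].
\end{equation}

In its $p$-adic form, the conjecture was proved by Loeser \cite{Lo} for plane
curves, by Kimura, Sato, and Zhu \cite{KSZ} for relative invariants of
irreducible prehomogeneous spaces, such as the determinant, and by Howald,
Musta\c{t}\u{a}, and Yuen \cite{HMY} for monomial ideals. Docampo \cite{Do}
described the arcs on determinantal varieties and computed the zeta function
for minors of a square matrix. L\H{o}rincz, Raicu, Walther, and Weyman
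\cite{LRWW} found the Bernstein--Sato polynomials of the maximal minors and of
the submaximal Pfaffians, and deduced the conjecture for these two families.
For smaller minors and Pfaffians, Chen and Zuo \cite{CZ} and Chen, Shi, Xu, and
Zuo \cite{CSXZ} established the weak form of the conjecture, which concerns
monodromy eigenvalues and sees a pole only modulo $\Z$. As far as we know, the
strong form has remained open for these ideals.

Our main result, Theorem~\ref{T:main}, is that \eqref{E:SMC} holds whenever $X$
is a product of spaces of generic, symmetric and skew-symmetric matrices and
$I$ is stable under the natural product of general linear groups. The ideal
need not be radical or generated in a single degree. Monomial ideals are the
case of $1\times1$ matrices. In contrast with \cite{LRWW}, we never compute
$b_{I,x}$, and we obtain no information on the multiplicities of its roots.

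We produce roots by integrating the functional equation of $b_{I,x}$ over a
cycle, a method which for one function goes back to Malgrange \cite{Ma} and
Loeser \cite{Lo}. The usual difficulty is to find a nonzero period. For an
ideal, the generators may be chosen freely and only the sum of their exponents
is prescribed. Giving suitable generators the exponent $-1$ turns the period
into a Cauchy residue. In Section~\ref{s:roots} we deduce that $-A/N$ is a root
for every Rees valuation of every ideal.

In Section~\ref{s:poles} we bound the poles of an invariant ideal by the rays
of a fan, as in \cite{HMY}. Not all of these rays are Rees valuations. We show
in Section~\ref{s:comparison} that the directions which the ideal fails to
separate form a product of varieties $SL_k$, $SL_k/SO_k$ and $SL_{2k}/Sp_{2k}$,
whose compact forms supply the rest of the cycle. Section~\ref{s:app} treats
degeneracy loci, including Schubert varieties of rectangular shape and
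Brill--Noether loci.

\section{Roots from residues}\label{s:roots}

\subsection{}
In this section $X$ is smooth and affine, with \'etale coordinates
$x_1,\dots,x_d$, and $\omega=dx_1\wedge\cdots\wedge dx_d$. Let $f_0,\dots,f_M$
be nonzero generators of $I$. For $s=(s_0,\dots,s_M)$ write
$f^s=\prod f_j^{s_j}$ and $|s|=\sum s_j$. The polynomial $b_I$ is the monic
polynomial of least degree such that
\begin{equation}\label{E:b}
b_I(|s|)\,f^s\ \in \sum_{c\in\Z^{M+1},\ |c|=1} D_X[s]\cdot
\prod_{c_j<0}\binom{s_j}{-c_j}\,f^{s+c},
\end{equation}
where $D_X$ is the ring of differential operators. It does not depend on the
choice of generators. See \cite[Section 2]{BMS}. The local polynomial $b_{I,x}$
is the polynomial of the restriction of $I$ to any sufficiently small affine
neighborhood of $x$.

\subsection{}\label{ss:chart}
Let $Y$ be a smooth affine variety and $t$ a function on $Y$ whose zero scheme
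$S$ is smooth and irreducible. Let $F$ be a smooth variety with
$\dim Y+\dim F=d$. Suppose that $F$ carries a regular form $\omega_F$ of top
degree and a closed oriented submanifold $\Gamma$, of real dimension $\dim F$,
with $\int_\Gamma\omega_F\ne0$. We allow $F$ to be a point.

Let $A$ and $N$ be positive integers. We call a morphism
$\pi:Y\times F\to X$ a \emph{residue chart of type} $(A,N)$ for $I$ if the
following hold.

(a) $\pi^*\omega=t^{A-1}\,\omega_Y\wedge\omega_F$, where $\omega_Y$ is a
regular top form on $Y$ which is nonzero at some point of $S$.

(b) For each $f\in I$, the function $t^{-N}\pi^*f$ is regular, and its
restriction $\bar f$ to $S\times F$ is a function on $S$ alone.

(c) Some $\bar f$ is nonzero, and the ratios of the functions $\bar f$
generate a field of transcendence degree $\dim S$.

The \emph{center} of $\pi$ is the closure of $\pi(S\times F)$.

\begin{prop}\label{P:root}
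If $x$ lies in the center of a residue chart of type $(A,N)$, then
$b_{I,x}(-A/N)=0$.
\end{prop}

\begin{proof}
Let $X'=\{h\ne0\}$ be a neighborhood of $x$ on which the Bernstein--Sato
polynomial of $I$ is $b_{I,x}$. Fix $f_0\in I$ with $\bar f_0\ne0$. The
restriction of $\pi^*h$ to $S\times F$ equals $\overline{hf_0}/\bar f_0$, so it
is a function $h_0$ on $S$. It is nonzero because $x$ lies in the center.

We first choose the generators. Put $e=\dim S$. By (c), there are
$f_1,\dots,f_e\in I$ such that the functions $y_i=\bar f_i/\bar f_0$ are
algebraically independent. Take $o\in S$ at which $\bar f_0$, $h_0$ and
$\omega_Y$ are nonzero and the $y_i$ are local coordinates. Subtracting a
constant multiple of $f_0$ from $f_i$, we arrange that $y_i(o)=0$. Complete
$f_0,\dots,f_e$ to a system of generators $f_0,\dots,f_M$. Adding constant
multiples of $f_0$, we arrange that $\bar f_j(o)\ne0$ for $j>e$.

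Next we choose the cycle. Extend the $y_i$ holomorphically to a neighborhood of
$o$ in $Y$, so that $(t,y)$ are coordinates there. Let $\rho>0$ be so small
that, on the polydisc $|y_i|\le\rho$ in $S$, the functions $h_0$ and $\bar f_j$
for $j>e$ have no zero and $|\bar f_0/\bar f_0(o)-1|<1$. Put
$v_j=t^{-N}\pi^*f_j$. By compactness there is $\rho'>0$ such that on
\[
\Delta=\{|t|\le\rho',\ |y_1|=\dots=|y_e|=\rho\}\times\Gamma
\]
the functions $\pi^*h,v_0,\dots,v_M$ have no zero and $|v_0/\bar f_0(o)-1|<1$.
In particular $v_0$ has a holomorphic logarithm near $\Delta$. Let
$C\subset\Delta$ be the closed $d$-manifold on which $|t|=\rho'$.

Now specialize \eqref{E:b} on $X'$ at
\[
s=\alpha=\Bigl(e-\frac AN,\ \underbrace{-1,\dots,-1}_{e},\ 0,\dots,0\Bigr),
\qquad |\alpha|=-\frac AN.
\]
Every differential operator is a function plus a sum of operators
$\partial_i\circ Q_i$. Hence there are finitely many $g_c\in\co(X')$, with
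$|c|=1$, and a regular $(d-1)$-form $\eta$ on $X'\setminus\{\prod f_j=0\}$ such
that
\begin{equation}\label{E:forms}
b_{I,x}(-A/N)\,\omega=\sum_c g_c f^c\,\omega+d\eta
+\sum_j\alpha_j\frac{df_j}{f_j}\wedge\eta .
\end{equation}
The function $\Phi=t^{-A}v_0^{\alpha_0}(v_1\cdots v_e)^{-1}$ is holomorphic and
single-valued near $C$, and $d\Phi/\Phi=\sum_j\alpha_j\,\pi^*(df_j/f_j)$. Pull
back \eqref{E:forms}, multiply by $\Phi$, and integrate over $C$.

The last two terms give $\int_C d(\Phi\,\pi^*\eta)=0$. Since $|c|=1$, the form
$\Phi\,\pi^*(g_cf^c\omega)$ is $t^{N-1}$ times a form holomorphic near
$\Delta$. Its integral vanishes by Cauchy's theorem in $t$. Finally, write
$\omega_Y=w\,dt\wedge dy_1\wedge\dots\wedge dy_e$. At $t=0$ we have
$v_0=\bar f_0$ and $v_i=\bar f_0\,y_i$ for $1\le i\le e$. Taking the residue in
$t$ and then in the $y_i$ gives
\[
\int_C\Phi\,\pi^*\omega
=\pm(2\pi\sqrt{-1})^{e+1}\,\bar f_0(o)^{-A/N}\,w(o)\int_\Gamma\omega_F\ne0 .
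\]
Therefore $b_{I,x}(-A/N)=0$.
\end{proof}

\subsection{}
The \emph{Rees valuations} of $I$ are the orders of vanishing along the
components of the divisor defined by $I$ on its normalized blow-up
$\pi:X^+\to X$.

\begin{thm}\label{T:Rees}
Let $E\subset X^+$ be such a component, $N=\ord_E I$ and
$A=1+\ord_E\pi^*\omega$. Then $b_{I,x}(-A/N)=0$ for every $x\in\pi(E)$.
\end{thm}

\begin{proof}
Let $F$ be a point. Let $Y\subset X^+$ be a smooth affine open subset such that
$S=E\cap Y$ is nonempty, smooth, and defined by one equation $t$. Then (a) and
(b) hold. Choose generators $f_0,\dots,f_M$ of $I$ with $\bar f_0\neq0$. They
define a finite map $E\to X\times\mathbb P^M$. The function field of its image
is generated by the ratios $\bar f_j/\bar f_0$ and $\overline{hf_0}/\bar f_0$
for $h\in\co(X)$. This gives (c), and Proposition~\ref{P:root} applies.
\end{proof}

In particular, \eqref{E:SMC} holds for every ideal whose normalized blow-up is
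a log resolution.

\section{Poles of invariant ideals}\label{s:poles}

\subsection{}\label{ss:matrix}
By a \emph{matrix space} we mean one of the following representations, with
$m\le n$ in the first row. The action is $g\cdot x=g_1xg_2^{\rm T}$ for
$g=(g_1,g_2)$ in the first row, and $g\cdot x=gxg^{\rm T}$ in the others.
\[
\begin{array}{l|c|c|c|c}
\text{space}&\text{group}&\epsilon&r&\kappa_{i+1}\\ \hline
\text{generic } m\times n&GL_m\times GL_n&1&m&(m-i)(n-i)\\
\text{symmetric } m\times m&GL_m&1&m&(m-i)(m-i+1)/2\\
\text{skew-symmetric } m\times m&GL_m&2&\lfloor m/2\rfloor&(m-2i)(m-2i-1)/2
\end{array}
\]
Here $0\le i<r$, and $\kappa_{i+1}$ is the dimension of the matrix space
obtained by deleting $\epsilon i$ rows and columns.

For $1\le j\le r$, let $\phi_j(x)=\wedge^jx\in\wedge^j\C^m\otimes\wedge^j\C^n$
in the first two cases (with $n=m$ in the second), and
$\phi_j(x)=x^{\wedge j}/j!\in\wedge^{2j}\C^m$ in the third. The map $\phi_j$ is
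equivariant. Its coordinates are the minors of size $j$, or the Pfaffians of
size $2j$. Let $J_j$ be the ideal which they generate, and $\delta_j$ the
leading principal minor or Pfaffian. We need three facts.

(1) The translates of $\delta_j$ span the same space as the coordinates of
$\phi_j$.

(2) Up to scalars, the highest weight vectors in the coordinate ring are the
monomials in $\delta_1,\dots,\delta_r$. For (1) and (2), see \cite{DEP},
\cite{Ab} and \cite{AD}.

(3) There is a proper birational morphism $\mu$ onto the matrix space from a
smooth variety with a simple normal crossings divisor $E_1+\dots+E_r$, such
that $J_j$ pulls back to the ideal of $\sum_{i\le j}(j-i+1)E_i$ and the
relative canonical divisor is $\sum_i(\kappa_i-1)E_i$. This is the construction
of complete collineations, quadrics and skew forms \cite{Va,Th}. We recall the
proof in the Appendix.

\subsection{}\label{ss:inv}
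From now on $X=\prod_aX_a$ is a finite product of matrix spaces, $G$ is the
product of their groups, and $I\subset\co(X)$ is a nonzero $G$-stable ideal.
Let $\Lambda=\{(a,j):1\le j\le r_a\}$. For $\lambda=(a,j)$, the symbols
$\phi_\lambda$, $\delta_\lambda$, $J_\lambda$, $\kappa_\lambda$, $E_\lambda$
refer to the factor $X_a$. For a function $f$ and $g\in G$, put
$f^g(x)=f(g\cdot x)$. For $\sigma\in\N^\Lambda$, put
$\delta_\sigma=\prod\delta_\lambda^{\sigma_\lambda}$.

By \ref{ss:matrix}(2), there is a finite set $\Sigma\subset\N^\Lambda$ such
that $I$ is generated by the functions $\delta_\sigma^g$ with $\sigma\in\Sigma$
and $g\in G$. Along any given arc, \ref{ss:matrix}(1) shows that
$\ord\delta_\lambda^g\ge\ord J_\lambda$, with equality for general $g$. Hence
\begin{equation}\label{E:ord}
\ord I=\min_{\sigma\in\Sigma}\ \sum_\lambda\sigma_\lambda\ord J_\lambda .
\end{equation}

For $\nu\in\R^\Lambda$, with the convention $\nu_{a,0}=0$, define
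\[
A(\nu)=\sum_{a,j}\kappa_{a,j}(\nu_{a,j}-\nu_{a,j-1}),\qquad
N_\sigma(\nu)=\sum_{a,j}\sigma_{a,j}(\nu_{a,1}+\dots+\nu_{a,j}),
\]
and $N(\nu)=\min_{\sigma\in\Sigma}N_\sigma(\nu)$. Let $\Sigma_\nu\subset\Sigma$
be the set on which the minimum is attained.

\subsection{}
Let $\mathcal C\subset\R^\Lambda$ be the cone defined by
$0\le\nu_{a,1}\le\dots\le\nu_{a,r_a}$ for all $a$. The cones
$\{\nu\in\mathcal C:N_\sigma(\nu)=N(\nu)\}$ and their faces form a fan with
support $\mathcal C$. We say that $\nu$ is \emph{extremal} if it is the
primitive integral vector on a ray of this fan and $N(\nu)>0$.

A \emph{block} of $\nu\in\mathcal C$ is a maximal set of indices $(a,j)$, with
$a$ fixed, on which $\nu$ is constant. This constant is the \emph{height} of
the block. Finally, put
\[
X_\nu=\{x\in X:\ \phi_\lambda(x)=0\text{ whenever }\nu_\lambda>0\}.
\]

\begin{lem}\label{L:ray}
Let $\nu$ be extremal. Let $\nu'\in\R^\Lambda$ be constant on each block of
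$\nu$ and zero on the blocks of height $0$. If $N_\sigma(\nu')$ has the same
value for all $\sigma\in\Sigma_\nu$, then $\nu'\in\R\nu$. If this value is $0$,
then $\nu'=0$.
\end{lem}

\begin{proof}
For small $\theta\in\R$, the vector $\nu+\theta\nu'$ lies in the same open face
of $\mathcal C$ as $\nu$, and $\Sigma_{\nu+\theta\nu'}=\Sigma_\nu$. So it lies
in the smallest cone of the fan containing $\nu$, which is $\R_{\ge0}\nu$. The
last assertion follows from $N(\nu)>0$.
\end{proof}

\begin{prop}\label{P:poles}
The series $Z_{I,x}(T)$ lies in the algebra generated over $\hM[T]$ by the
inverses of $1-\LL^{-A(\nu)}T^{N(\nu)}$, where $\nu$ is extremal and
$x\in X_\nu$.
\end{prop}

\begin{proof}
Let $\mu$ be the product of the morphisms in \ref{ss:matrix}(3), and let
$\nu\in\mathcal C\cap\Z^\Lambda$. Consider the arcs having order
$\nu_{a,j}-\nu_{a,j-1}$ along $E_{a,j}$ for all $(a,j)$. On these arcs
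$J_{a,j}$ has order $\nu_{a,1}+\dots+\nu_{a,j}$, so $I$ has order $N(\nu)$ by
\eqref{E:ord}. Put $\tau(\nu)=\{(a,j):\nu_{a,j}>\nu_{a,j-1}\}$, and let
$E^\circ_\tau$ be the set of points which lie on $E_\lambda$ exactly for
$\lambda\in\tau$. The change of variables formula \cite{DL2} gives, up to a
normalizing power of $\LL$,
\[
Z_{I,x}(T)=\sum_{\nu\in\mathcal C\cap\Z^\Lambda}
[E^\circ_{\tau(\nu)}\cap\mu^{-1}(x)]\,(\LL-1)^{|\tau(\nu)|}\,
\LL^{-A(\nu)}\,T^{N(\nu)} .
\]

Triangulate the fan without adding rays. On the relative interior of each cone,
$\tau(\nu)$ is a fixed set $\tau$, and $A$ and $N$ are linear. The sum over its
lattice points is thus a polynomial in $T$ divided by
$\prod(1-\LL^{-A(\nu)}T^{N(\nu)})$, where $\nu$ runs over the primitive
generators of the cone. We have $A(\nu)>0$, so a factor with $N(\nu)=0$ is a
unit of $\hM$. If the cone contributes, then $x\in\mu(E^\circ_\tau)$, so
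$J_\lambda$ vanishes at $x$ for all $\lambda\in\tau$. Each generator $\nu$ has
$\tau(\nu)\subset\tau$, and $J_{a,j+1}\subset J_{a,j}$. Hence $x\in X_\nu$.
\end{proof}

\section{Comparison of poles and roots}\label{s:comparison}

\subsection{}
Fix an extremal vector $\nu$. We shall construct a residue chart of type
$(A(\nu),N(\nu))$ with center $X_\nu$, taking for $\omega$ a translation
invariant form on $X$.

Consider one factor of $X$, and drop the index $a$. Let its blocks have heights
$h_1<\dots<h_l$ and sizes $k_1,\dots,k_l$, and put $p_i=k_1+\dots+k_i$. Divide
the rows, and also the columns, into consecutive groups of sizes
$\epsilon k_1,\dots,\epsilon k_l$, followed by the remaining ones, if any. Let
$\cu_a$ be the corresponding subgroup of block lower unitriangular matrices
(pairs of such matrices in the generic case). Let $F_i$ be the variety of
square matrices of size $\epsilon k_i$, generic, symmetric or skew-symmetric as
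the factor is, whose determinant, or Pfaffian in the last case, is $1$. For
$u\in\cu_a$, $c_i\in\C^*$, $z_i\in F_i$ and $t\in\C$, form the matrix
\begin{equation}\label{E:chart}
u\cdot\diag(t^{h_1}c_1z_1,\ \dots,\ t^{h_l}c_lz_l,\ 0).
\end{equation}

Call an index $\lambda\in\Lambda$ \emph{used} if $\sigma_\lambda>0$ for some
$\sigma\in\Sigma_\nu$. Call the $i$-th block \emph{silent} if $h_i>0$ and no
index $j$ with $p_{i-1}<j<p_i$ is used.

When all the factors are considered together, we write $h_B,c_B,z_B,F_B$ for
the data of a block $B$, and $\cu=\prod\cu_a$. Choose one block $B_0$ of
positive height, and let $\mathbb T$ be the torus of all $(c_B)$ with
$c_{B_0}=1$. Put
\[
S=\cu\times\mathbb T\times\prod_{B\text{ not silent}}F_B,\qquad
Y=\C\times S,\qquad F=\prod_{B\text{ silent}}F_B,
\]
with $t$ the coordinate on $\C$. Then \eqref{E:chart} defines
$\pi:Y\times F\to X$. At $t=0$ the matrix \eqref{E:chart} is zero if $h_1>0$.
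If $h_1=0$, it runs over a dense set of matrices of rank $\epsilon p_1$. So the
closure of $\pi(S\times F)$ is $X_\nu$.

\subsection{}
Each $F_B$ is one of the homogeneous spaces $SL_k$, $SL_k/SO_k$,
$SL_{2k}/Sp_{2k}$, and has a nonzero invariant top form $\omega_B$. It contains
the compact simply connected manifold $\Gamma_B=SU(k)$, $SU(k)/SO(k)$ or
$SU(2k)/Sp(k)$ respectively. The tangent spaces of $\Gamma_B$ are real forms of
those of $F_B$. Thus $\omega_B$ restricts to a nonzero invariant form on
$\Gamma_B$, that is, to a nonzero constant multiple of a volume form. Let
$\omega_F$ and $\Gamma$ be the products of the $\omega_B$ and of the $\Gamma_B$
over the silent blocks. Then $\int_\Gamma\omega_F\ne0$.

\begin{lem}\label{L:a}
The morphism $\pi$ satisfies \ref{ss:chart}{\rm(a)} with $A=A(\nu)$.
\end{lem}

\begin{proof}
First set $t=1$ and let every $c_B$ vary, including $c_{B_0}$. By block
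Gaussian elimination, $u$ and the matrices $c_Bz_B$ are coordinates on an open
subset of $X$. So the map $(u,c,z)\mapsto\eqref{E:chart}$ is \'etale. The
invertible functions on $\cu$ and on the $F_B$ are constant. Hence the pullback
of $\omega$ is a nonzero constant times
\[
\prod_Bc_B^{\beta_B}\ \bigwedge_B\frac{dc_B}{c_B}\wedge du\wedge
\bigwedge_B\omega_B
\]
for some integers $\beta_B$, where $du$ is an invariant top form on $\cu$.

In one factor, multiply $c_i,\dots,c_l$ by a common scalar. This fixes the
first $\epsilon p_{i-1}$ rows and columns, and multiplies the Schur complement
of their common submatrix by that scalar. The Schur complement ranges over a
space of dimension $\kappa_{p_{i-1}+1}$, so
$\beta_i+\dots+\beta_l=\kappa_{p_{i-1}+1}$. Summation by parts gives
$\sum_B\beta_Bh_B=A(\nu)$. Now replace $c_B$ by $t^{h_B}c_B$ and set
$c_{B_0}=1$. The monomial acquires the factor $t^{A(\nu)}$, and
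$dc_{B_0}/c_{B_0}$ becomes $h_{B_0}\,dt/t$.
\end{proof}

\subsection{}
We return to one factor. Let $j=p_{i-1}+q$ with $1\le q\le k_i$. The value of
$\phi_j$ on a block diagonal matrix is a sum of wedge products of values of
$\phi_{q_1},\dots,\phi_{q_l}$ on the blocks, where $q_1+\dots+q_l=j$. Since the
heights increase strictly, exactly one term has the lowest order in $t$. Thus
$\pi^*\phi_j=t^{\nu_1+\dots+\nu_j}(\bar\phi_j+O(t))$, where
\begin{equation}\label{E:initial}
\bar\phi_j=c_1^{k_1}\cdots c_{i-1}^{k_{i-1}}c_i^{\,q}\ \,
u\cdot\bigl(\mathbf e_{i-1}\wedge\phi_q(z_i)\bigr).
\end{equation}
Here $\mathbf e_{i-1}=\phi_{k_1}(z_1)\wedge\dots\wedge\phi_{k_{i-1}}(z_{i-1})$.
It is a constant, because $\phi_{k_i}$ is constant on $F_i$ for every $i$. Note
that $\bar\phi_j$ vanishes nowhere.

\begin{lem}\label{L:b}
The morphism $\pi$ satisfies \ref{ss:chart}{\rm(b)} with $N=N(\nu)$.
\end{lem}

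\begin{proof}
It is enough to treat $f=h\,\delta_\sigma^g$ with $h\in\co(X)$ and
$\sigma\in\Sigma$. The function $\pi^*\delta^g_\sigma$ is divisible by
$t^{N_\sigma(\nu)}$. So $t^{-N(\nu)}\pi^*f$ is regular, and $\bar f=0$ unless
$\sigma\in\Sigma_\nu$. In that case $\overline{\delta_\sigma^g}$ is a product
of linear forms in the $\bar\phi_\lambda$ with $\lambda$ used. By
\eqref{E:initial}, $\bar\phi_j$ involves $z_i$ only if $p_{i-1}<j<p_i$. Hence
$\overline{\delta_\sigma^g}$ involves no $z_B$ with $B$ silent. The restriction
of $\pi^*h$ to $t=0$ involves only $u$ and the blocks of height $0$, which are
not silent.
\end{proof}

\begin{lem}\label{L:c}
The morphism $\pi$ satisfies \ref{ss:chart}{\rm(c)}.
\end{lem}

\begin{proof}
Let $W\subset I$ be the finite-dimensional space spanned by the
$\delta_\sigma^g$ with $\sigma\in\Sigma_\nu$ and by their products with the
matrix entries. For $\xi\in S$ and a used index $\lambda$, let
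$P_{\lambda,\xi}(g)$ be the leading principal coordinate of
$g\cdot\bar\phi_\lambda(\xi)$. This is a polynomial in the entries of $g$. By
\ref{ss:matrix}(1), it is nonzero and determines $\bar\phi_\lambda(\xi)$. We
have
\begin{equation}\label{E:product}
\overline{\delta_\sigma^g}(\xi)=\prod_\lambda P_{\lambda,\xi}(g)^{\sigma_\lambda}
\qquad(\sigma\in\Sigma_\nu).
\end{equation}
So the functions $\bar f$, $f\in W$, have no common zero and define a morphism
$\psi:S\to\mathbb P(W^*)$. It suffices to prove that $\psi$ has finite fibers.

Fix a fiber, and say that a quantity is \emph{known} if it takes finitely many
values on this fiber. The entries of $\pi|_{t=0}$ are ratios of functions
$\bar f$ with $f\in W$, so $\pi|_{t=0}$ is known. The polynomial
\eqref{E:product} in $g$ is fixed up to a scalar, and it has finitely many
divisors up to scalars. Hence the line $[\bar\phi_\lambda]$ is known for every
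used $\lambda$. We now recover $u$, $z$ and $c$ in turn.

\smallskip
(i) \emph{The element $u$ is known.} Work in one factor. Let $U_i\subset\C^m$
be the image under $u$ of the span of the first $\epsilon p_i$ basis vectors.
In the generic case there is a second such flag in $\C^n$, to which the same
argument applies. These flags determine $u$.

Let $p_{i-1}<j\le p_i$. By \eqref{E:initial} and the nondegeneracy of $z_i$,
the space $U_i$ is the smallest one whose exterior algebra contains
$\bar\phi_j$. If $j<p_i$, then moreover
$U_{i-1}=\{v:v\wedge\bar\phi_j=0\}$. (For minors, both statements refer to the
first tensor factor.) Consequently $U_i$ is known as soon as some index $j$ is
used with
\begin{equation}\label{E:range}
p_{i-1}<j<p_{i+1}\quad\text{if } i<l,\qquad\qquad
p_{l-1}<j\le p_l\quad\text{if } i=l.
\end{equation}

If $h_i=0$, then $i=1$, and $U_1$ is the column space of $\pi|_{t=0}$. Suppose
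that $h_i>0$ and that no index in the range \eqref{E:range} is used. If $i<l$,
let $\nu'$ equal $k_{i+1}$ on block $i$ and $-k_i$ on block $i+1$. If $i=l$,
let $\nu'$ equal $1$ on block $l$. In both cases let $\nu'$ vanish on the rest
of $\Lambda$. Then $\nu'_1+\dots+\nu'_j=0$ outside the range \eqref{E:range}.
So $N_\sigma(\nu')=0$ for all $\sigma\in\Sigma_\nu$, contradicting
Lemma~\ref{L:ray}.

\smallskip
(ii) \emph{The matrix $z_i$ is known if block $i$ is not silent.} If $h_i=0$,
then $c_iz_i$ is the upper left block of $\pi|_{t=0}$. Its determinant or
Pfaffian is $c_i^{k_i}$, so both $c_i$ and $z_i$ are known.

Otherwise some $j=p_{i-1}+q$ with $0<q<k_i$ is used. By (i) and
\eqref{E:initial}, the line $[\phi_q(z_i)]$ is known. It remains to see that
$z\mapsto[\phi_q(z)]$ has injective differential on $F_i$. Let $\dot z$ lie in
its kernel at $z$. For minors, $\dot zz^{-1}\in\mathfrak{gl}_{k_i}$ acts by a
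scalar on $\wedge^q\C^{k_i}$, so it is a scalar. For Pfaffians,
$z^{\wedge(q-1)}\wedge(\dot z-\theta z)=0$ for some $\theta\in\C$. Since
$q-1\le k_i-2$, multiplication by $z^{\wedge(q-1)}$ is injective on
$\wedge^2\C^{2k_i}$, by the Lefschetz theorem for a symplectic vector space. In
both cases $\dot z\in\C z$. As $\dot z$ is tangent to $F_i$, it is zero.

\smallskip
(iii) \emph{The point $c\in\mathbb T$ is known.} Fix $u$ and the $z_B$. By
\eqref{E:initial}, for $\sigma\in\Sigma_\nu$ the function
$\overline{\delta_\sigma^g}$ is a constant, nonzero for general $g$, times a
character $\chi_\sigma$ of $\mathbb T$. So the ratios
$\chi_\sigma/\chi_{\sigma'}$ are known, and by (ii) so are the characters $c_B$
with $h_B=0$. We show that their common kernel is finite.

A cocharacter of $\mathbb T$ is an integral vector $\nu'$ which is constant on
blocks and zero on $B_0$. Its pairing with $\chi_\sigma$ is $N_\sigma(\nu')$.
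If it takes values in the common kernel, then $\nu'\in\R\nu$ by
Lemma~\ref{L:ray}. Since $h_{B_0}>0$, this forces $\nu'=0$.
\end{proof}

\subsection{}
We can now prove the main result.

\begin{thm}\label{T:main}
Let $X$ be a product of matrix spaces, $I\subset\co(X)$ a nonzero $G$-stable
ideal, and $x\in X$.

(1) If $\nu$ is extremal and $x\in X_\nu$, then $-A(\nu)/N(\nu)$ is a root of
$b_{I,x}$.

(2) The strong monodromy conjecture \eqref{E:SMC} holds for $I$ at $x$.
\end{thm}

\begin{proof}
By Lemmas \ref{L:a}, \ref{L:b} and \ref{L:c}, $\pi$ is a residue chart of type
$(A(\nu),N(\nu))$ with center $X_\nu$. So (1) follows from
Proposition~\ref{P:root}. Part (2) follows from (1) and
Proposition~\ref{P:poles}.
\end{proof}

\section{Applications}\label{s:app}

\subsection{}
Let $X$ be a single matrix space and $I=J_j$. Then $N$ is linear, and the
extremal vectors are $(0,\dots,0,1,\dots,1)$ with $i$ zeros, for $0\le i<j$.
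For this vector $A=\kappa_{i+1}$ and $N=j-i$.

\begin{cor}
For $0\le i<j$, the numbers
\[
-\frac{(m-i)(n-i)}{j-i},\qquad -\frac{(m-i)(m-i+1)}{2(j-i)},\qquad
-\frac{(m-2i)(m-2i-1)}{2(j-i)}
\]
are roots of the Bernstein--Sato polynomials of, respectively, the minors of
size $j$ of a generic $m\times n$ matrix, the minors of size $j$ of a symmetric
$m\times m$ matrix, and the Pfaffians of size $2j$ of a skew-symmetric
$m\times m$ matrix. They include all the poles of the corresponding motivic
zeta functions.
\end{cor}

For $j=m$ the first list is $-n,\dots,-(n-m+1)$, the full set of roots found in
\cite{LRWW}.

\subsection{}
The polynomial $b_{I,x}$ and, up to a power of $\LL$, the series $Z_{I,x}$ are
unchanged by \'etale maps and by taking a product with an affine space. Hence
they are unchanged by smooth pullback.

Let $M$ be a smooth variety with finitely many maps of vector bundles, each of
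them generic, symmetric or skew-symmetric in type. Together they form a section
of a bundle with fiber a product $X$ of matrix spaces and structure group $G$.
Each $G$-stable ideal of $\co(X)$ defines an ideal on $M$. If the section is
transverse to the strata given by the $G$-orbits, then the induced map from the
frame bundle of $M$ to $X$ is smooth. Theorem~\ref{T:main} therefore gives the
following.

\begin{cor}\label{C:loci}
Under this transversality assumption, \eqref{E:SMC} holds at every point of $M$
for the ideal defined by any nonzero $G$-stable ideal of $\co(X)$. In
particular, it holds for the degeneracy loci of the given maps and for their
intersections.
\end{cor}

\subsubsection{Schubert varieties}
For a subspace $E\subset\C^n$, the locus $\{V:\dim(V\cap E)\ge i\}$ in the
Grassmannian of $k$-planes is a degeneracy locus of the map $V\to\C^n/E$. This
map is transverse to the rank strata, because the linear map
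$\mathrm{Hom}(\C^k,\C^n)\to\mathrm{Hom}(\C^k,\C^n/E)$ is surjective. For
several general subspaces $E$, the strata meet transversally by Kleiman's
theorem \cite{Kl}. So Corollary~\ref{C:loci} applies to the Schubert varieties
indexed by rectangles and to intersections of their general translates, such as
the Richardson varieties defined by two rectangles. Our argument does not cover
the Schubert variety of an arbitrary partition.

\subsubsection{Brill--Noether loci}
For a smooth projective curve $C$, the scheme
$W^r_d(C)\subset\mathrm{Pic}^d(C)$ is a degeneracy locus of a map of vector
bundles. Transversality at a line bundle $L$ is the injectivity of the Petri
map $H^0(L)\otimes H^0(K_C\otimes L^{-1})\to H^0(K_C)$; see
\cite[Chapter IV]{ACGH}. By Gieseker's theorem \cite{Gi}, this holds for all
$L$ when $C$ is general. Thus every proper Brill--Noether locus of a general
curve satisfies the strong monodromy conjecture.

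\section*{Appendix}

We prove \ref{ss:matrix}(3) by induction on $r$. Let $\mu$ be obtained by
blowing up $J_1$, then the pullback of $J_2$, and so on up to $J_r$. The first
step is the blow-up of the origin. Every nonzero matrix has a translate on
which $\delta_1\ne0$. So this blow-up is covered by the translates of the chart
\[
x=t\ u\cdot\diag(\mathbf 1,x').
\]
Here $\mathbf 1$ is the matrix of size $\epsilon$ with determinant or Pfaffian
$1$, the element $u$ runs over the affine space of block lower unitriangular
matrices (or pairs of them), and $x'$ runs over the matrix space $X'$ with
$\epsilon$ fewer rows and columns.

In this chart the Jacobian is a unit times $t^{\kappa_1-1}$. Moreover
$J_1=(t)$, and $J_j=t^jJ'_{j-1}$ for $j\ge2$, where primes refer to $X'$. This
settles the case $r=1$. For $r>1$, the remaining blow-ups are those of $X'$,
multiplied by the affine space with coordinates $(t,u)$. Put $E_1=\{t=0\}$ and
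$E_i=E'_{i-1}$ for $i\ge2$. Since $\kappa_i=\kappa'_{i-1}$, the induction
hypothesis gives all the assertions over the chart. The formulas for the
pullbacks of the $J_j$ determine the $E_i$, so these divisors agree on the
overlaps of the charts. \qed

\begin{thebibliography}{CSXZ}

\bibitem[Ab]{Ab} S. Abeasis, \emph{Gli ideali $GL(V)$-invarianti in $S(S^2V)$},
Rend. Mat. (6) \textbf{13} (1980), 235--262.

\bibitem[AD]{AD} S. Abeasis and A. Del Fra, \emph{Young diagrams and ideals of
Pfaffians}, Adv. Math. \textbf{35} (1980), 158--178.

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, and J. Harris,
\emph{Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem[BMS]{BMS} N. Budur, M. Musta\c{t}\u{a}, and M. Saito,
\emph{Bernstein--Sato polynomials of arbitrary varieties}, Compos. Math.
\textbf{142} (2006), 779--797.

\bibitem[CSXZ]{CSXZ} Y. Chen, Q. Shi, Y. Xu, and H. Zuo, \emph{On the monodromy
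conjecture, holomorphy conjecture, and embedded Nash problem for Pfaffian
ideals}, preprint, 2025.

\bibitem[CZ]{CZ} Y. Chen and H. Zuo, \emph{On the monodromy conjecture for
determinantal varieties}, preprint, 2025.

\bibitem[DEP]{DEP} C. De Concini, D. Eisenbud, and C. Procesi, \emph{Young
diagrams and determinantal varieties}, Invent. Math. \textbf{56} (1980),
129--165.

\bibitem[DL1]{DL} J. Denef and F. Loeser, \emph{Motivic Igusa zeta functions},
J. Algebraic Geom. \textbf{7} (1998), 505--537.

\bibitem[DL2]{DL2} J. Denef and F. Loeser, \emph{Germs of arcs on singular
algebraic varieties and motivic integration}, Invent. Math. \textbf{135}
(1999), 201--232.

\bibitem[Do]{Do} R. Docampo, \emph{Arcs on determinantal varieties}, Trans.
Amer. Math. Soc. \textbf{365} (2013), 2241--2269.

\bibitem[Gi]{Gi} D. Gieseker, \emph{Stable curves and special divisors: Petri's
conjecture}, Invent. Math. \textbf{66} (1982), 251--275.

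\bibitem[HMY]{HMY} J. Howald, M. Musta\c{t}\u{a}, and C. Yuen, \emph{On Igusa
zeta functions of monomial ideals}, Proc. Amer. Math. Soc. \textbf{135} (2007),
3425--3433.

\bibitem[KSZ]{KSZ} T. Kimura, F. Sato, and X.-W. Zhu, \emph{On the poles of
$p$-adic complex powers and the $b$-functions of prehomogeneous vector spaces},
Amer. J. Math. \textbf{112} (1990), 423--437.

\bibitem[Kl]{Kl} S. Kleiman, \emph{The transversality of a general translate},
Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Lo]{Lo} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes
de Bernstein}, Amer. J. Math. \textbf{110} (1988), 1--21.

\bibitem[LRWW]{LRWW} A. L\H{o}rincz, C. Raicu, U. Walther, and J. Weyman,
\emph{Bernstein--Sato polynomials for maximal minors and sub-maximal
Pfaffians}, Adv. Math. \textbf{307} (2017), 224--252.

\bibitem[Ma]{Ma} B. Malgrange, \emph{Int\'egrales asymptotiques et monodromie},
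Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 405--430.

\bibitem[Th]{Th} M. Thaddeus, \emph{Complete collineations revisited}, Math.
Ann. \textbf{315} (1999), 469--495.

\bibitem[Va]{Va} I. Vainsencher, \emph{Complete collineations and blowing up
determinantal ideals}, Math. Ann. \textbf{267} (1984), 417--432.

\end{thebibliography}

\end{document}
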